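\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\tr{\operatorname{tr}}
\def\Div{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\cY{\mathcal{Y}}
\def\R{\mathbb{R}}
\def\Sn{\mathbb{S}^n}
\def\E{\mathbb{E}}
\def\e{\varepsilon}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Rigidity of maps which decrease large distances]{Scalar curvature rigidity of maps which decrease large distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Llarull's rigidity theorem needs no information at small scales. Let $d$ be a distance on a closed oriented $n$-manifold which is a uniform limit of distance functions of metrics with scalar curvature at least $n(n-1)$. If a continuous map $f$ of non-zero degree to the unit sphere satisfies $d_{\Sn}(f(x),f(x'))\le \max\{d(x,x'),\theta\}$ for some $\theta<1/50$, then $f$ is a distance isometry. The scale does not depend on the dimension, and no spin condition is imposed. This extends a theorem of Lee-Tam \cite{LeeTam}, in which $\theta=0$ and the metric tensors converge uniformly. The map is regularized by a Steiner point construction, and the metric by a Ricci-DeTurck flow with a forcing term.
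\end{abstract}

\maketitle

\section{introduction}

A basic principle of scalar curvature geometry, surveyed in \cite{GromovLecture}, is that the round sphere cannot be enlarged unless its scalar curvature drops somewhere. Let $h$ be the standard metric of the unit sphere $\Sn\subset\R^{n+1}$. Throughout the paper, $M$ is a closed connected oriented manifold of dimension $n\ge2$, and $\cR$ denotes scalar curvature.

\begin{thm}[\cite{Llarull}]\label{t-Llarull}
Suppose that $(M,g)$ is spin and $\cR(g)\ge n(n-1)$. Then every smooth $1$-Lipschitz map $(M,g)\to(\Sn,h)$ of non-zero degree is an isometry.
\end{thm}

Gromov \cite[Section 4.5]{GromovLecture} asked whether smoothness is needed here. Lipschitz maps and $W^{1,p}$ metrics, $p>n$, were treated with Dirac operators by Cecchini-Hanke-Schick \cite{CHS} for even $n$, and later in \cite{CHSS} for odd $n$. Using geometric flows, Lee-Tam obtained the following.

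\begin{thm}[\cite{LeeTam}]\label{t-LT}
Suppose that $M$ is spin and that $g_0$ is a $C^0$ metric which is a uniform limit of smooth metrics with $\cR\ge n(n-1)$. Then every $1$-Lipschitz map $(M,d_{g_0})\to\Sn$ of non-zero degree is a distance isometry.
\end{thm}

The spin condition was removed from Theorem \ref{t-Llarull} by Cecchini-Wang-Xie-Zhu \cite{CWXZ} for $n=4$, and recently by Wang-Wang-Xie-Zhu \cite{WWXZ} for all $n$. The argument of \cite{LeeTam} is a reduction to the smooth case, so the condition can be dropped from Theorem \ref{t-LT} as well.

These results still have two infinitesimal hypotheses. The map must contract arbitrarily short distances, and the approximating metrics must converge as tensors. In this work we remove both, using the following notions.

\begin{defn}\label{d-scale}
Let $\theta\ge0$. A continuous map $f$ from a metric space $(X,d)$ to $\Sn$ is distance decreasing above scale $\theta$ if
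$$d_h(f(x),f(x'))\le\max\{d(x,x'),\theta\}\qquad\text{for all }x,x'\in X.$$
\end{defn}

\begin{defn}\label{d-scalar}
Let $d$ be a distance on $M$ inducing its topology. We write $\cR(d)\ge\sigma_0$ if there are smooth metrics $g_i$ on $M$ such that $d_{g_i}\to d$ uniformly on $M\times M$ and $\liminf_i\min_M\cR(g_i)\ge\sigma_0$.
\end{defn}

\begin{rem}
Definition \ref{d-scale} says nothing about pairs whose images are within distance $\theta$, so it gives no modulus of continuity for $f$. Definition \ref{d-scalar} is much weaker than $C^0$ convergence of tensors. The latter preserves lower scalar curvature bounds \cite{Gromov2014,Bamler}. In contrast, Lee-Topping \cite{LeeTopping} showed that for $n\ge 4$ every metric $g$ conformal to $h$ has $\cR(d_g)\ge0$; see also \cite{KazarasXu}.
\end{rem}

Our main result is that the rigidity survives.

\begin{thm}\label{t-main}
Let $d$ be a distance on $M^n$ with $\cR(d)\ge n(n-1)$. Suppose that $f:(M,d)\to\Sn$ has non-zero degree and is distance decreasing above some scale $\theta<\frac1{50}$. Then $f$ is a distance isometry.
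\end{thm}

This contains Theorem \ref{t-LT}. To our knowledge, the case $\theta>0$ is new even for smooth metrics on $\Sn$ with $f$ the identity, and the case $\theta=0$ is new even for spin manifolds. We have not optimized the number $\frac1{50}$; what matters is that it does not depend on $n$. For $\theta=\pi$ the condition on $f$ is empty, and we do not know whether the theorem holds for every $\theta<\pi$. We do not treat area decreasing maps, for which the non-spin problem is open \cite{WWXZ}.

Theorem \ref{t-main} follows from an estimate for smooth metrics.

\begin{thm}\label{t-quant}
There are $\e_0,\alpha,C>0$ depending only on $n$ with the following property. Let $0<\e\le\e_0$, let $g$ be a smooth metric on $M$ with $\cR(g)\ge n(n-1)-\e$, and let $f:(M,d_g)\to\Sn$ have non-zero degree and be distance decreasing above scale $\frac1{50}$. Then there is a map $s:\Sn\to M$, not necessarily continuous, such that for all $p,p'\in\Sn$,
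$$d_h(f(s(p)),p)\le C\e^\alpha,\qquad |d_g(s(p),s(p'))-d_h(p,p')|\le C\e^\alpha.$$
\end{thm}

Stability of Theorem \ref{t-Llarull} was studied by Allen-Bryden-Kazaras \cite{ABK} for $n=3$ and by Hirsch-Zhang \cite{HirschZhang} for spin manifolds. Those works assume pointwise bounds on $df$, and their estimates depend on an isoperimetric constant, a Sobolev constant or the multiplicity of $f$. Since the constants in Theorem \ref{t-quant} depend only on $n$, the manifolds may also vary along the sequence.

\begin{cor}\label{c-GH}
Suppose that closed connected oriented manifolds $(M_i^n,g_i)$ with $\cR(g_i)\ge n(n-1)-o(1)$ converge in the Gromov-Hausdorff sense to a compact metric space $X$. Let $f:X\to\Sn$ be distance decreasing above some scale $\theta<\frac1{50}$, and suppose that $f$ is the uniform limit of continuous maps $f_i:M_i\to\Sn$ of non-zero degree. Then there is a distance preserving map $s:\Sn\to X$ with $f\circ s=\mathrm{id}$.
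\end{cor}

Here $s$ need not be onto, because wells and tunnels can be attached to $\Sn$ with arbitrarily small loss of scalar curvature when $n\ge3$ \cite{Sweeney}.

The proof has three steps. First we replace $f$ by a smooth map whose differential has trace norm at most $n$. We make no attempt to obtain a $1$-Lipschitz map. The construction uses the classical Steiner point of a convex body \cite{Schneider}, and is in the spirit of the averaging arguments of Burago-Ivanov \cite{BuragoIvanov} and Besson-Courtois-Gallot \cite{BCG}. It lets us apply the trace norm comparison theorem of \cite{WWXZ}, which is the one deep result that we quote.

Second, we find a nearby metric whose weighted Ricci tensor is close to $(n-1)g$ in $L^1$. This is a quantitative form of the deformation argument of Bourguignon and Kazdan (see \cite{Kazdan}). As in \cite{Bamler,LeeTam}, it rests on the $C^0$ stability of the Ricci-DeTurck flow \cite{Simon,KochLamm}. The Bochner formula then gives an almost isometric immersion of a large region into $\Sn$. Here we discard a bad set and use equations of minimal graph type, two devices which also appear in work on stability of the positive mass theorem \cite{DongSong,WangZhang}.

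Third, we show that the immersion does not behave like a branched cover. We do this by following its sheets through Witten's deformation \cite{Witten} of the Laplacian.

Section \ref{s-map} regularizes the map and Section \ref{s-flow} the metric. The immersion is constructed in Section \ref{s-imm}, and its sheets are separated in Section \ref{s-sheets}. The results stated above are proved in Section \ref{s-proof}.

We write $C,c,\alpha$ for positive constants depending only on $n$, which may change from line to line. If $A$ is a linear map from an $n$-dimensional Euclidean space to $\R^{n+1}$ with singular values $\lambda_i$, we put $\|A\|_1=\sum\lambda_i$ and $|A|^2=\sum\lambda_i^2$. The distance $\dist(A)$ from $A$ to the linear isometric embeddings satisfies
\begin{equation}\label{e-dist}
\dist(A)^2=\sum(\lambda_i-1)^2=|A|^2-2\|A\|_1+n.
\end{equation}

\section{Smoothing of maps which decrease large distances}\label{s-map}

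In this section $\theta=\frac1{50}$, and $g$ is a smooth metric on $M$ with no curvature assumption. We will prove the following.

\begin{thm}\label{t-smooth}
Let $f:(M,d_g)\to\Sn$ be distance decreasing above scale $\theta$, and let $\lambda>1$. Then there is a smooth map $\hat f$ homotopic to $f$ such that, with respect to $\lambda^2g$,
\begin{equation}\label{e-smooth}
\dist(d\hat f)^2+|\hat f-f|^2\le C\big(n-\|d\hat f\|_1\big).
\end{equation}
In particular $\|d\hat f\|_1\le n$.
\end{thm}

For $x\in M$, $y\in\R^{n+1}$ and $t\ge0$, let
$$H_t(x,y)=\max\{\la f(x'),y\ra: d_g(x,x')\le t\}.$$
Let $\mu(t)=\min\{2\theta,3\theta-t\}$ on $[0,3\theta]$. Then $\int\mu=4\theta^2$ and
$$c_0:=2\int_0^{3\theta}\mu(t)\cos t\,dt=2\int_\theta^{3\theta}\sin t\,dt\ge7.99\,\theta^2.$$
Define
$$U(x,y)=\frac1{c_0}\int_0^{3\theta}\big(H_t(x,y)-H_t(x,-y)\big)\mu(t)\,dt.$$
If $f$ is the identity of $\Sn$, then $U(x,y)=\la x,y\ra$ for unit vectors $y$ away from $\pm x$. The next lemma says that, in general, any deviation from this model is paid for by a drop in $|\nabla_xU|$.

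\begin{lma}\label{l-U}
The function $U$ is locally Lipschitz. For almost every $(x,y)\in M\times\Sn$, the vector $v=\p_yU-f(x)$ satisfies
$$|\nabla_xU|+17|v|^2\le1,\qquad |\nabla_xU|-41\la v,f(x)\ra\le1.$$
\end{lma}

\begin{proof}
We have $H_t(x',y)\le H_{t+r}(x,y)$ for $r=d_g(x,x')$. Hence $\int H_t\mu\,dt$ is Lipschitz in $x$, and its gradient has norm at most $\int_\theta^{3\theta}(H_t-H_0)\,dt$. Fix $x$ and a unit vector $y$, and put
$$q=f(x),\qquad e_t=2\sin t-H_t(x,y)-H_t(x,-y),\qquad E=\frac1{c_0}\int_\theta^{3\theta}e_t\,dt.$$
Then $|\nabla_xU|\le1-E$ almost everywhere. It remains to prove $|v|^2\le E/17$ and $-\la v,q\ra\le E/41$.

Let $b_t^\pm\in f(\overline B(x,t))$ realize $H_t(x,\pm y)$, and write $b_t^\pm=m_t\pm l_t$. For almost every $y$, these points are the gradients of the convex function $H_t(x,\cdot)$ at $\pm y$ for almost every $t$. Therefore
\begin{equation}\label{e-v}
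v=\frac2{c_0}\int_0^{3\theta}(m_t-q\cos t)\,\mu(t)\,dt.
\end{equation}
Let $k_t=\cos t-\la m_t,q\ra$ and $z_t=(m_t-q\cos t,\ l_t-y\sin t)\in\R^{2n+2}$. Since $|m_t|^2+|l_t|^2=1$ and $\la l_t,y\ra=\sin t-\frac12e_t$,
\begin{equation}\label{e-z}
|z_t|^2=2k_t\cos t+e_t\sin t.
\end{equation}
If $t\ge\theta$, then $d_h(b_t^\pm,q)\le t$. Hence
\begin{equation}\label{e-large}
-\tfrac12e_t\tan t\le k_t\le0,\qquad e_t\ge0,\qquad |z_t|^2\le e_t\sin t\qquad(t\ge\theta).
\end{equation}

Now let $t\le\theta$ and $s\in[2\theta,3\theta]$. We claim that
\begin{equation}\label{e-width}
e_t\le e_s/\cos s.
\end{equation}
Write the latitudes $\arcsin\la b_s^\pm,y\ra$ as $\beta\pm(s-\sigma)$, where $0\le\sigma\le s$. Every point of $\overline B(x,s)$ is within distance $s-t$ of $\overline B(x,t)$, and $s-t\ge\theta$. So the latitude of $b_t^+$ is at least $\beta+(t-\sigma)$, and that of $b_t^-$ is at most $\beta-(t-\sigma)$. This gives $H_t(x,y)+H_t(x,-y)\ge2\cos\beta\sin(t-\sigma)$ if $t\ge\sigma$, and the same inequality is trivial if $t<\sigma$. Thus
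\begin{align*}
e_t&\le2(1-\cos\beta)\sin t+2\sigma\cos\beta,\\
e_s&=2\sin s-2\cos\beta\sin(s-\sigma)\ge2(1-\cos\beta)\sin s+2\sigma\cos\beta\cos s,
\end{align*}
and \eqref{e-width} follows.

Next, $d_h(b_t^\pm,b_s^\mp)\le s+t$ gives $\la m_t,m_s\ra-\la l_t,l_s\ra\ge\cos(s+t)$. Expanding this inequality,
$$k_t\cos s\le-k_s\cos t+\tfrac12e_t\sin s+\tfrac12e_s\sin t+|z_t||z_s|.$$
Let $\varrho=e_s\tan s$. By \eqref{e-large} and \eqref{e-width}, the first three terms on the right add up to at most $\frac54\varrho$, and $e_t\sin t\le0.51\varrho$. By \eqref{e-z},
$$|z_t||z_s|\le\tfrac14|z_t|^2+|z_s|^2\le\tfrac12\max\{k_t,0\}+1.13\varrho.$$
Since $\cos s\ge0.998$, we obtain $k_t\le5\varrho$ and $|z_t|^2\le11\varrho$ for all $t\le\theta$.

Choose $s$ with $e_s\le c_0E/\theta$, so that $\varrho\le3.01c_0E$. Then \eqref{e-v} and \eqref{e-large} give
\begin{align*}
-\la v,q\ra&\le\frac2{c_0}\cdot2\theta^2\cdot5\varrho\le60.2\,\theta^2E\le\frac E{41},\\
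|v|^2&\le\frac{16\theta^2}{c_0^2}\int|z_t|^2\mu\,dt\le\frac{16\theta^2}{c_0^2}\big(22\theta^2\varrho+6\theta^2c_0E\big)\le145\,\theta^2E\le\frac E{17}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-smooth}]
From now on gradients are taken with respect to $\lambda^2g$. By Lemma \ref{l-U}, the quantities $|\nabla_xU|+16|v|^2$ and $|\nabla_xU|-40\la v,f\ra$ are bounded by a constant smaller than $1$. Both are convex in the $1$-jet of $U$, with continuous coefficients. We mollify $U$ on $M\times\Sn$ and extend it homogeneously in $y$. So we may assume that $U$ is smooth for $y\ne0$, and that everywhere on $M\times\Sn$,
\begin{equation}\label{e-U}
|v|^2\le E/16,\qquad \la v,f\ra\ge-E/40,\qquad\text{where now }E:=1-|\nabla_xU|\in[0,1].
\end{equation}

For $p\in\Sn$, let $\E_p$ be the average over unit vectors $y\perp p$, and define
$$S(x,p)=n\,\E_p[U(x,y)\,y]\in T_p\Sn.$$
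Before mollification, this is a weighted average of the Steiner points of the projections to $p^\perp$ of the convex hulls of $f(\overline B(x,t))$. Put $q=f(x)$ and $\bar E=\E_pE$. By the divergence theorem in $p^\perp$, $S(x,p)$ is the projection of $q+\E_pv$ to $p^\perp$. Since $|v|\le\frac14$, the vector field $S(x,\cdot)$ points inward along the boundary of the hemisphere centred at $q$. At a zero $p$ in this hemisphere,
\begin{equation}\label{e-pq}
\sin^2d_h(p,q)\le|\E_pv|^2\le\bar E/16.
\end{equation}
When $p$ is rotated with velocity $e$, a vector $y\perp p$ moves with velocity $-\la y,e\ra p$. So the covariant derivative of $S(x,\cdot)$ at $p$ is $-L$, where
$$L=n\,\E_p[\la q+v,p\ra\,y\otimes y].$$
By \eqref{e-U} and \eqref{e-pq}, at a zero we have
$$\la q+v,p\ra\ge1-\frac{\bar E}{16}-\frac E{40}-\frac{E+\bar E}{32}\ge1-\frac{E+\bar E}{10}.$$
Hence $L\ge I-N$, where $N=\frac n{10}\E_p[(E+\bar E)\,y\otimes y]$ satisfies $0\le N\le\frac15I$ and $\tr N=\frac n5\bar E$. In particular, all zeros in the hemisphere are non-degenerate and have the same index. By the Poincar\'e-Hopf theorem there is exactly one, which we call $\hat f(x)$.

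The map $\hat f$ is homotopic to $f$. By the implicit function theorem it is smooth, and
$$d\hat f=L^{-1}\,n\,\E_p[y\otimes\nabla_xU],\qquad p=\hat f(x).$$
Since $(1-t)^{-2}\le1+3t$ on $[0,\frac15]$, we have $\E_p|L^{-1}y|^2=\frac1n\tr L^{-2}\le1+\frac35\bar E$. Therefore
$$\|d\hat f\|_1\le n\,\E_p\big[|L^{-1}y|(1-E)\big]\le n\big(1+\tfrac35\bar E\big)^{\frac12}(1-\bar E)^{\frac12}\le n-\tfrac n5\bar E.$$
By Bessel's inequality, $|n\,\E_p[y\otimes\nabla_xU]|^2\le n$. The operator norm of $L^{-1}$ is at most $1+C\bar E$, so $|d\hat f|^2\le n+C\bar E$. Now \eqref{e-smooth} follows from \eqref{e-dist} and \eqref{e-pq}.
\end{proof}

\section{Ricci-DeTurck flow with a forcing term}\label{s-flow}

In this section we turn the scalar curvature bound into an integral bound for a weighted Ricci tensor. We use the following theorem, which has no spin assumption.

\begin{thm}[{\cite[Theorem 2.1 and Lemma 2.2]{WWXZ}}]\label{t-WWXZ}
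Let $N^{n+1}$ be a compact oriented Riemannian manifold whose boundary has mean curvature $H$, and let $F:\p N\to\Sn$ be smooth. If the quadratic form
$$\int_N\Big(\frac{4n}{n-1}|\nabla\psi|^2+\cR\,\psi^2\Big)+2\int_{\p N}(H-\|dF\|_1)\psi^2$$
has positive lowest eigenvalue, then $F$ has degree zero.
\end{thm}

The next lemma follows as in \cite[Section 2.2]{WWXZ}.

\begin{lma}\label{l-Listing}
If $F:(M,g)\to\Sn$ is smooth and has non-zero degree, then
$$\lambda_1\big(-4\Delta+\cR-\tfrac{n-1}n\|dF\|_1^2\big)\le0.$$
\end{lma}

\begin{proof}
Suppose that this eigenvalue is $2\eta>0$. Let $N=M\times[0,\ell]$. Use $F$ on $M\times\{0\}$ and a constant map on $M\times\{\ell\}$. Put $A=\frac{4n}{n-1}\ge4$ and $B=\frac{n-1}n\|dF\|_1^2+\eta$. On each segment $\{x\}\times[0,\ell]$,
$$\int_0^\ell(A\psi'^2+B\psi^2)\ge\sqrt{AB}\tanh\big(\ell\sqrt{B/A}\big)\psi(0)^2\ge2\|dF\|_1\psi(0)^2,$$
provided that $\ell$ is large. So the form in Theorem \ref{t-WWXZ} is at least $\eta\int\psi^2$, a contradiction.
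\end{proof}

Until the end of Section \ref{s-sheets} we work in the following setting. The number $\tau>0$ is small depending on $n$, and $g_0$ is a smooth metric on $M$. The map $f:M\to\Sn$ is smooth of non-zero degree, and $f_0:M\to\Sn$ is continuous. With respect to $g_0$,
\begin{equation}\label{e-setting}
\cR(g_0)\ge n(n-1)-\tau^2,\qquad \dist(df)^2+|f-f_0|^2\le CD_0,\qquad D_0:=n-\|df\|_1.
\end{equation}
Let $w:M\to\R^{n+1}$ solve the linear equation
\begin{equation}\label{e-w}
\Delta_{g_0}(f+w)=w-nf.
\end{equation}
The maximum principle gives $|f+w|\le n+1$. Put $D_1=|w|^2+|dw|_{g_0}^2$, and fix a smooth function $D\ge0$ with $|D-D_0-D_1|\le\tau^2$. For a metric $g$, let $J=\log(dv_g/dv_{g_0})$.

\begin{lma}\label{l-upper}
There is $c_1=c_1(n)>0$ such that every smooth metric with $|g-g_0|_{g_0}\le\tau$ satisfies
$$\lambda_1\big(-3\Delta_g+\cR(g)-n(n-1)+2(n-1)J+c_1D\big)\le C\tau^2.$$
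\end{lma}

\begin{proof}
Let $s>0$ be a small dimensional constant; the constants $C$ in this proof do not depend on it. Let $A$ be the matrix of $df$ in a $g_0$-orthonormal frame. For any matrix $B$, \eqref{e-dist} gives
$$2\|A+B\|_1-2\|A\|_1\le2\la A,B\ra+|B|^2+2\dist(A)|B|.$$
The left side has absolute value at most $C|B|$, and $\|A\|_1^2\le n^2-nD_0$. Using \eqref{e-setting}, we get
$$\tfrac1n\|A+B\|_1^2\le n-\tfrac34D_0+2\la A,B\ra+C|B|^2.$$
Take $A+B=(A+s\,dw)(I+k)^{-1/2}$ with $k=g-g_0$. This is the matrix of $d(f+sw)$ in a $g$-orthonormal frame. Since $\la A^TA,k\ra=2J+O(\tau\sqrt{D_0}+\tau^2)$,
$$\tfrac1n\|d(f+sw)\|_{1,g}^2\le n-\tfrac12D_0-2J+2s\la df,dw\ra_{g_0}+C(s^2D_1+\tau^2).$$
Moreover $|f+sw|^{-2}=1-2s\la f,w\ra+O(s^2|w|^2)$. So the map $f_s=(f+sw)/|f+sw|$, which is homotopic to $f$, satisfies
$$\tfrac1n\|df_s\|_{1,g}^2\le n-\tfrac14D_0-2J+2s\big(\la df,dw\ra_{g_0}-n\la f,w\ra\big)+C(s^2D_1+\tau^2).$$
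Let $X=e^{-J}\sum_aw_a\nabla^{g_0}(f_a+w_a)$. Then $|X|^2\le CD_1$, and by \eqref{e-w},
$$e^J\Div_gX=\la df,dw\ra_{g_0}-n\la f,w\ra+D_1=O(\sqrt{D_1}+D_1).$$
For small $s$ and $\tau$ it follows that
$$\tfrac1n\|df_s\|_{1,g}^2\le n-2J-\tfrac14D_0-sD_1+2s\Div_gX+C\tau^2.$$
Finally, $2s(n-1)\int\psi^2\Div_gX\le\int(|\nabla\psi|^2+Cs^2D_1\psi^2)$ for every $\psi$. Fixing $s$ small and applying Lemma \ref{l-Listing} to $f_s$ proves the lemma.
\end{proof}

The idea is now to increase this eigenvalue by pushing $g$ in a direction $P$ which is bounded only in $C^0$. A slow Ricci flow keeps the metrics in a compact set. Let $\widetilde\nabla$ be the connection of $g_0$, and let $W^k=g^{pq}(\Gamma^k_{pq}-\widetilde\Gamma^k_{pq})$ be the DeTurck vector field. For $\kappa>0$, consider
\begin{equation}\label{e-flow}
\p_tg=\kappa\big(-2\Ric(g)+\mathcal L_Wg\big)+P(t),\qquad g(0)=g_0.
\end{equation}

\begin{lma}\label{l-flow}
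There is $c_2=c_2(n)>0$ such that the following holds for all $\kappa$ small enough in terms of $g_0$ and $\tau$. Let $P(t)$ be a piecewise constant family of smooth symmetric tensors with $|P|_{g_0}\le c_2\tau$. Then \eqref{e-flow} has a solution on $[0,1]$, smooth in space, with
$$|g-g_0|+\sqrt\kappa\,|\widetilde\nabla g|\le\tau.$$
The metrics $g(t)$ are bounded in $C^{1,1/2}$ independently of $P$. Their higher derivatives are bounded in terms of $g_0$, $\kappa$ and the spatial derivatives of $P$.
\end{lma}

\begin{proof}
Multiply $g_0$, $g$ and $P$ by $\kappa^{-1}$. This reduces \eqref{e-flow} to the case $\kappa=1$, with a background metric whose unit balls are as close to Euclidean as we like. In particular we may assume $|\Rm(g_0)|\le c_2\tau$. By the standard form of the Ricci-DeTurck equation \cite{Simon}, the tensor $k=g-g_0$ satisfies
$$|(\p_t-\Delta_{g_0})k|\le C\big(c_2\tau+|k||\widetilde\nabla^2k|+|\widetilde\nabla k|^2\big)$$
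as long as $|k|\le\frac12$. Let $\mathcal N(t)$ be the supremum over $x\in M$ of the $W^{2,1}_p$ norm of $k$ on $B(x,1)\times[0,t]$, where $p=2(n+2)$. Since $k(0)=0$, we have $\|k(t)\|_{C^{1,1/2}}\le C\mathcal N(t)$. The $L^p$ estimate for the heat equation gives $\mathcal N(t)\le C(c_2\tau+\mathcal N(t)^2)$ for $t\le1$. By continuity, $\mathcal N(t)\le Cc_2\tau$ as long as the solution exists. Higher derivatives are estimated by differentiating the equation in space. Hence the solution exists on $[0,1]$, and the lemma follows for small $c_2$.
\end{proof}

For a measure $m=e^{-\phi}dv_g$ we write $\Ric_m=\Ric+\nabla^2\phi$, $\Div_mY=\Div Y-\la\nabla\phi,Y\ra$ and $\Delta_m=\Div_m\nabla$.

\begin{thm}\label{t-Ricci}
There are a smooth metric $g$ with $|g-g_0|\le2\tau$ and a smooth probability measure $m=e^{-\phi}dv_g$ such that
$$\int_M(|\nabla\phi|^2+D)\,dm\le C\tau^2,\qquad\int_M|\Ric_m-(n-1)g|\,dm\le C\tau.$$
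\end{thm}

\begin{proof}
Fix $\kappa\le\tau^2$ as in Lemma \ref{l-flow}, with $\sqrt\kappa\,|dD|\le\tau$. Along \eqref{e-flow}, put
$$V=n(n-1)-2(n-1)J-c_1tD,\qquad\lambda(t)=\lambda_1\big(-(2+t)\Delta+\cR-V\big).$$
Then $\lambda(0)\ge-\tau^2$, and $\lambda(t)\le C\tau^2$ by Lemma \ref{l-upper}. Let $e^{-\phi/2}$ be the normalized ground state, $m=e^{-\phi}dv_g$ and $b=\frac14(2-t)$. Then
\begin{equation}\label{e-lambda}
\lambda=(1-b)\int(\cR+|\nabla\phi|^2)\,dm+b\int\cR\,dm-\int V\,dm.
\end{equation}
Since $m$ minimizes this expression among probability measures, we may vary $m$ as we please when computing a first variation of $\lambda$.

In the direction $P$ we keep $m$ fixed. By Perelman's formula \cite[Section 1]{Perelman}, the variation is $-\int\la\cE,P\ra\,dm$, where
\begin{equation}\label{e-E}
\cE=\Ric_m-(n-1)g-b\,\big(d\phi\otimes d\phi+(\Delta_m\phi)g\big).
\end{equation}
The eigenvalue equation reads $\cR+(1-b)(2\Delta_m\phi+|\nabla\phi|^2)=V+\lambda$. Combining it with the trace of \eqref{e-E},
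\begin{equation}\label{e-trace}
\big(1+(n-2)b\big)\Delta_m\phi=V+\lambda-n(n-1)-\tr\cE.
\end{equation}

In the direction $-2\Ric+\mathcal L_Wg$ we vary $m$ by $-\Delta(e^{-\phi})dv_g+\mathcal L_Wm$. The first two integrals in \eqref{e-lambda} then have variations $2\int|\Ric_m|^2dm$ and $2\int|\Ric|^2dm$; see \cite{Perelman,Li}. So the variation of $\lambda$ is at least
$$\int\Big(2(n-1)\big(\la W,\nabla\phi\ra-\cR\big)+\la\nabla V,\nabla\phi+W\ra\Big)dm.$$
Here $\int\cR\,dm\le\lambda+\int V\,dm\le C$ and $\sqrt\kappa(|W|+|\nabla V|)\le C\tau$. Adding the explicit dependence of $\lambda$ on $t$, we obtain
$$\lambda'\ge\Theta(t,P(t))-C\tau^2,\qquad\Theta(t,P):=\int\Big(\frac18|\nabla\phi|^2+c_1D-\la\cE,P\ra\Big)dm.$$

Let $P_1=0,P_2,\dots$ be a $C^1$-dense sequence in the set of smooth symmetric tensors with $|P|_{g_0}\le c_2\tau$. Fix $N$. For forcing terms with values in $\{P_1,\dots,P_N\}$, the metrics $g(t)$ lie in a fixed $C^\infty$-compact set. So the functions $\Theta(\cdot,P_j)$, $j\le N$, have a modulus of continuity which does not depend on the forcing term. Divide $[0,1]$ into sufficiently short intervals, and use on each one the $P_j$ which maximizes $\Theta$ at its left endpoint. Then
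$$\lambda'\ge\max_{j\le N}\Theta(t,P_j)-C\tau^2\ge-C\tau^2.$$
Hence $|\lambda|\le C\tau^2$ on $[0,1]$, and $\max_{j\le N}\Theta(t_N,P_j)\le C\tau^2$ at some time $t_N$. Let $(g_N,\phi_N)$ be the data at that time.

The metrics $g_N$ are bounded in $C^{1,1/2}$. In coordinates, their scalar curvatures are sums of bounded terms and first derivatives of terms bounded in $C^{1/2}$. By the Harnack inequality and the $C^{1,1/2}$ estimate for equations in divergence form \cite[Chapter 8]{GT}, the functions $\phi_N$ are bounded in $C^{1,1/2}$ as well. Pass to a subsequence along which $t_N$ and $\lambda(t_N)$ converge and $(g_N,\phi_N)\to(g,\phi)$ in $C^1$.

The identities \eqref{e-E} and \eqref{e-trace} pass to the limit as distributions of order one, and the limit has $\Theta(P)\le C\tau^2$ whenever $|P|\le c_2\tau$. Thus $\int(|\nabla\phi|^2+D)\,dm\le C\tau^2$, and $\cE\,dm$ is a measure of total variation at most $C\tau$. By \eqref{e-trace} and \eqref{e-E}, the same is true of $(\Ric_m-(n-1)g)\,dm$.

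It remains to mollify $g$ and $\phi$, using a partition of unity. The tensor $\Ric_m$ is linear in the second derivatives of $(g,\phi)$ with $C^1$ coefficients, and its other terms are continuous. By Friedrichs' commutator lemma, it commutes with mollification up to an error which tends to zero uniformly. So a fine mollification, with $m$ normalized, has the required properties.
\end{proof}

\section{An almost isometric immersion}\label{s-imm}

We fix $g$ and $m$ from Theorem \ref{t-Ricci}. In this section we deform $f$ to a map which is almost isometric on a set of almost full measure. Since $\Ric_m$ is controlled only in $L^1$, the Bochner formula
\begin{equation}\label{e-Bochner}
\int\big(\tr(\nabla Y)^2+\Ric_m(Y,Y)\big)\,dm=\int(\Div_mY)^2\,dm
\end{equation}
is useful only for bounded vector fields. Here $\tr(\nabla Y)^2=\nabla_iY^j\nabla_jY^i$. The following lemma produces such fields. Fix a smooth concave function $\Psi:[0,\infty)\to[0,2)$ with $\Psi'>0$ and $\Psi(s)=s$ for $s\le1$.

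\begin{lma}\label{l-res}
Let $T,k>0$, let $\varphi$ be smooth, $\beta=e^{-\varphi}$, and let $w$ be Lipschitz. There is $v\in C^2(M)$ with $|v|\le\max|w|$ such that
\begin{equation}\label{e-res}
\Div_m(\beta Y)=k\beta^2(v-w),\qquad\text{where }Y=T\,\Psi\Big(\frac{|p|}T\Big)\frac p{|p|},\quad p=\beta\nabla v.
\end{equation}
We have $|Y|\le\min\{2T,|p|\}$, and $Y=p$ wherever $|Y|\le T$. Almost everywhere,
\begin{equation}\label{e-Kato}
\tr(\nabla Y)^2\ge\big|\nabla|Y|\big|^2-|Y|^2|\nabla\varphi|^2.
\end{equation}
If $\varphi=0$, then the endomorphism $\nabla Y$ has real eigenvalues.
\end{lma}

\begin{proof}
Let $a=\p Y/\p p$. This matrix is symmetric and positive definite. It has the eigenvalue $a_1=\Psi'(|p|/T)$ in the direction of $p$, and the eigenvalues $a_i=|Y|/|p|\ge a_1$, $i\ge2$, on $p^\perp$.

Suppose first that $w$ is smooth. The maximum principle gives $|v|\le\max|w|$. To estimate the gradient, use the metric $\beta^{-2}g$ and the same measure $m$. In this metric $Y'=\beta Y$ equals $T\Psi(|\nabla v|/T)\nabla v/|\nabla v|$, and
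$$\Div_m\big(a\,\nabla\tfrac12|\nabla v|^2\big)=\tr\big(a(\nabla^2v)^2\big)+\Ric_m(Y',\nabla v)+\la\nabla(k\beta^2(v-w)),\nabla v\ra.$$
Since $Y'$ and $v$ are bounded, the right side is at least $k\beta^2|\nabla v|^2-C'|\nabla v|$, where $C'$ depends on the data. So $|\nabla v|$ is bounded at its maximum, and the equation is uniformly elliptic along solutions. Existence follows from the $C^{1,\alpha}$ and Schauder estimates and the continuity method \cite{GT}, applied with $sw$, $s\in[0,1]$, in place of $w$. The estimates up to $C^{2,\alpha}$ involve only the Lipschitz norm of $w$, so the general case follows by approximation.

Write $\nabla_ip_j=\beta v_{ij}-\varphi_ip_j$ as $S_{ij}+A_{ij}$, with $S$ symmetric and $A$ skew, in a frame whose first vector is parallel to $p$. Then
$$\tr(\nabla Y)^2=\sum a_ia_j(S_{ij}^2-A_{ij}^2)=\sum a_ia_j(\nabla_ip_j)^2-2\sum a_ia_jA_{ij}^2.$$
The first sum on the right is at least $\sum_ia_1^2(\nabla_ip_1)^2=|\nabla|Y||^2$. Also $2\sum a_ia_jA_{ij}^2\le a_1a_2|p|^2|\nabla\varphi|^2\le|Y|^2|\nabla\varphi|^2$. This proves \eqref{e-Kato}. If $\varphi=0$, then $\nabla Y=a\nabla^2v$ is conjugate to a symmetric matrix.
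\end{proof}

From now on, $\omega$ denotes a number of the form $C\tau^\alpha$, which may change from line to line.

\begin{prop}\label{p-imm}
There are a number $\e_1=C\tau^\alpha$, open sets $G'\Subset G\subset M$, a local diffeomorphism $F:G\to\Sn$, and functions $\zeta_0,\zeta_1,\zeta_2\in C_c^\infty(G;[0,1])$ with the following properties, where $\bar g=F^*h$.
\begin{enumerate}
\item[(i)] $|\bar g-g|+|F-f|\le\e_1$ on $G$.
\item[(ii)] $m(G')>\frac12$, $\zeta_0=1$ near $\overline{G'}$, and $\zeta_{i+1}=1$ on the support of $\zeta_i$.
\item[(iii)] The integrals with respect to $m$ of $|\nabla\bar g|^2$ over $G$, and of $|\nabla\zeta_i|^2$, $|\nabla\phi|^2$, $|f-f_0|^2$ and $|\Ric_m-(n-1)g|$ over $M$, are at most $\e_1$.
\end{enumerate}
\end{prop}

\begin{proof}
With $w$ from \eqref{e-w}, the vector fields $Z_a=e^{-J}\nabla^{g_0}(f_a+w_a)$ satisfy
$$|Z_a-\nabla f_a|+|\Div Z_a+nf_a|\le C(\tau+\sqrt D).$$
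Integrating by parts and using Theorem \ref{t-Ricci}, we get for every Lipschitz function $\psi$
\begin{equation}\label{e-weak}
\Big|\int\big(\la\nabla f_a,\nabla\psi\ra-nf_a\psi\big)dm\Big|\le C\tau\big(\|\psi\|_\infty+\|\nabla\psi\|_{L^2(m)}\big).
\end{equation}

Apply Lemma \ref{l-res} to the function $(n+1)f_a$, with $\varphi=0$, $k=1$ and $T=\tau^{-1/4}$. Call the solution $u_a$ and the vector field $Y_a$, and let $\xi_a=u_a-f_a$. Then $|\xi_a|\le C$ and $\Div_mY_a=\xi_a-nf_a$. By \eqref{e-Bochner},
\begin{equation}\label{e-B1}
\int\big(\tr(\nabla Y_a)^2+(n-1)|Y_a|^2\big)dm\le\int(\xi_a-nf_a)^2dm+C\tau T^2\le C.
\end{equation}
By \eqref{e-Kato}, it follows that $\int|\nabla|Y_a||^2dm\le C$ and $m\{|Y_a|\ge T/2\}\le CT^{-2}$.

Let $\eta_a=\min\{1,(2-2|Y_a|/T)_+\}$. On its support, $Y_a=\nabla u_a$. Test the equation for $u_a$ with $\psi=\eta_a\xi_a$ and subtract \eqref{e-weak}. This gives
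\begin{equation}\label{e-xi}
\int\eta_a(|\nabla\xi_a|^2+\xi_a^2)\,dm\le C\tau+C\int_{\{|Y_a|\ge T/2\}}\big|\nabla|Y_a|\big|\,dm\le\omega.
\end{equation}
Consequently $\int|\xi|^2dm\le\omega$, and $\sum_a\int|Y_a|^2dm\ge\int|df|^2dm-\omega\ge n-\omega$. Now sum \eqref{e-B1} over $a$, and use $\Div Y_a=\xi_a-nf_a+\la Y_a,\nabla\phi\ra$. We find
\begin{equation}\label{e-Hess}
\sum_a\int\tr(\nabla Y_a+f_aI)^2\,dm\le n^2-(n-1)n-2n+n+\omega=\omega.
\end{equation}
Each integrand is non-negative by the last assertion of Lemma \ref{l-res}. Where $|Y_a|<T$, it equals $|\mathcal H_a|^2$, with $\mathcal H_a=\nabla^2u_a+f_ag$.

Let $u=(u_a)$, and define $Q\ge0$ by
$$Q^2=|u-f|^2+\Big|\sum_a du_a\otimes du_a-g\Big|^2+\big|\nabla|u|^2\big|^2.$$
Everywhere, $\min\{Q^2,1\}\le C(|\xi|^2+|\nabla\xi|^2+D+\tau^2)$. On $\{Q<\frac12\}$ we have $\eta_a=1$ for all $a$, and $F=u/|u|$ is defined. There
$$F^*h=|u|^{-2}\Big(\sum_a du_a\otimes du_a-d|u|\otimes d|u|\Big).$$
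Differentiating, and using $\sum f_a^2=1$ and $\sum f_a\nabla f_a=0$, we obtain on this set
$$|F^*h-g|+|F-f|\le CQ,\qquad|\nabla Q|+|\nabla F^*h|\le C(Q+|\mathcal H|+|\nabla\xi|).$$
By \eqref{e-xi} and \eqref{e-Hess}, there is $\omega_0=C\tau^\alpha$ with
$$\int_M\min\{Q^2,1\}\,dm+\int_{\{Q<1/2\}}\big(|\nabla Q|^2+|\nabla F^*h|^2\big)\,dm\le\omega_0.$$
Put $Q_0=\omega_0^{1/4}$, $G=\{Q<5Q_0\}$ and $G'=\{Q<Q_0/2\}$. Let $\zeta_i$ be a standard cutoff function of $Q/Q_0$, equal to $1$ for $Q\le(i+1)Q_0$ and to $0$ for $Q\ge(i+2)Q_0$. Then $m(M\setminus G')+\int|\nabla\zeta_i|^2dm\le C\omega_0^{1/2}$. The remaining assertions follow from \eqref{e-setting} and Theorem \ref{t-Ricci}.
\end{proof}

\section{Separating the sheets}\label{s-sheets}

The map $F$ may have arbitrarily many sheets, and a priori they could be permuted by loops around $M\setminus G$. In this section we isolate one sheet. For a Lipschitz function $\psi$ with compact support in $G$, let
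$$N[\psi](p)=\Big(\sum_{x\in F^{-1}(p)}\psi(x)^2\Big)^{1/2},\qquad p\in\Sn.$$
This function is Lipschitz, and
\begin{equation}\label{e-N}
|\nabla N[\psi]|^2\le\sum_{F^{-1}(p)}|d\psi|_{\bar g}^2,\qquad|N[\psi]-N[\psi']|\le N[\psi-\psi'].
\end{equation}

\begin{thm}\label{t-sheet}
There is a Lipschitz function $\chi$ with compact support in $G$ such that $\int_G|f-f_0|^2\chi^2\,dv_{\bar g}\le\omega$ and
$$\big\|N[\Gamma\circ\chi]-1\big\|_{W^{1,2}(\Sn)}\le\omega$$
for every $4$-Lipschitz function $\Gamma:\R\to[0,1]$ with $\Gamma(0)=0$ and $\Gamma(1)=1$.
\end{thm}

Over a very small ball of $\Sn$ the sheets are obviously separate. We will double the scale repeatedly, and use a spectral gap at each step to keep them so. For $\Lambda\ge1$ and $y\in\Sn$, let
$$\varphi_{\Lambda,y}=\tfrac12(\Lambda-1)\big(1-\la\cdot,y\ra\big),\qquad\text{so that }|\nabla\varphi_{\Lambda,y}|_h^2\le\Lambda\varphi_{\Lambda,y}.$$
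Functions on $\Sn$ are regarded as functions on $G$ through $F$.

\begin{lma}\label{l-Witten}
Let $\varphi=\varphi_{\Lambda,y}$, and let $X$ be a Lipschitz $1$-form with compact support in $G$. Then
\begin{equation}\label{e-gap}
\Lambda\int|X|^2dm\le C\int\Big(|dX+d\varphi\wedge X|^2+\big(\Div_mX-\la d\varphi,X\ra\big)^2+\big(|\nabla\bar g|^2+|\nabla\phi|^2\big)|X|^2\Big)dm.
\end{equation}
Moreover, the probability measure on $\Sn$ proportional to $e^{-2\varphi}dv_h$ satisfies the Poincar\'e inequality with constant $C/\Lambda$.
\end{lma}

\begin{proof}
We first work with $\bar g$ and its volume measure. Then $\nabla^2\varphi=\frac1n(\Delta\varphi)\bar g$. Put $\mathcal A=\int(|\nabla X|^2+|\nabla\varphi|^2|X|^2)$. The Weitzenb\"ock formula for the Witten Laplacian gives
$$\mathcal B:=\int|dX+d\varphi\wedge X|^2+\big(\Div X-\la d\varphi,X\ra\big)^2=\mathcal A+\int\Big(n-1-\frac{n-2}n\Delta\varphi\Big)|X|^2.$$
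For any smooth function $a$ with $|a|\le1$, integration by parts shows that $\int\Div(a\nabla\varphi)|X|^2\le\mathcal A$. With $a=1$ we get $\mathcal B\ge\frac2n\mathcal A+\int|X|^2$. With $a=\la\cdot,y\ra$ we have $\Div(a\nabla\varphi)\ge\frac n2(\Lambda-1)-(n+1)|\nabla\varphi|$. Together these give
\begin{equation}\label{e-round}
\mathcal A+\Lambda\int|X|^2\le C\mathcal B.
\end{equation}
Apply \eqref{e-round} to $e^{-\phi/2}X$, and replace $\bar g$ by $g$ in $\mathcal B$. The error is bounded by the last term in \eqref{e-gap}, plus $C\e_1^2\mathcal A$, which is absorbed on the left. This proves \eqref{e-gap}.

The inequality \eqref{e-round} also holds on $\Sn$ itself. Applying it to $e^{-\varphi}dv$, where $v$ is a first non-constant eigenfunction of the weighted Laplacian, gives the Poincar\'e inequality.
\end{proof}

Given $\Lambda\ge1$, put $\delta=\e_1/\Lambda$ and $K=\sqrt{\log(1/\delta)}$. Note that $K$ is large when $\tau$ is small. Call a finite set $\cY'\subset\Sn$ \emph{sparse} if the caps $\{\varphi_{\Lambda,y}\le3K^2\}$, $y\in\cY'$, are pairwise disjoint. For such a set, let $\varphi_*=\min_{y\in\cY'}\varphi_{\Lambda,y}$. With $\rho(s)=\min\{1,(2-s)_+\}$, define
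$$\vartheta_0=\zeta_0\,\rho(2\varphi_*/K^2),\qquad\vartheta_1=\zeta_1\,\rho(\varphi_*/K^2),\qquad E(w)=\int_G|\nabla w|^2e^{-2\varphi_*}dm.$$

\begin{lma}\label{l-improve}
For every Lipschitz function $w$ with $|w|\le\vartheta_0$ there is a Lipschitz function $w^*$ with $|w^*|\le\vartheta_0$ such that
$$E(w^*)\le\Lambda\delta^{3/4},\qquad\Lambda\int_G(w^*-w)^2e^{-2\varphi_*}dm\le CE(w).$$
\end{lma}

\begin{proof}
Write $E=E(w)$ and suppose that $E>\Lambda\delta^{3/4}$. We will find $w'$ with $|w'|\le\vartheta_0$, $E(w')\le E/2$ and $\Lambda\int(w'-w)^2e^{-2\varphi_*}dm\le CE$. The lemma then follows by iterating and summing a geometric series.

Put $T_1=K^2\sqrt\Lambda$ and $T=2T_1e^{K^{3/2}}$. Since $K$ is large,
\begin{equation}\label{e-floor}
K^4T^2\e_1=4K^8e^{2K^{3/2}}\Lambda^2\delta\le\Lambda E.
\end{equation}
Let $\varphi=\zeta_2\,\sigma(\varphi_*)$, where $\sigma$ is smooth, $0\le\sigma'\le1$, $\sigma(s)=s$ for $s\le2K^2$, and $\sigma$ is constant for $s\ge3K^2$. Then $\varphi\ge0$ is smooth on $M$ and equals $\varphi_*$ on the support of $\vartheta_1$. Moreover,
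\begin{equation}\label{e-cut}
\begin{gathered}
|\nabla\varphi|^2\le CK^2\Lambda+CK^4|\nabla\zeta_2|^2,\qquad|\nabla\vartheta_1|^2\le CK^{-2}\Lambda+C|\nabla\zeta_1|^2,\\
E(\vartheta_0)\le C\e_1+C\Lambda e^{-K^2}\le C\e_1.
\end{gathered}
\end{equation}
Let $v$ and $Y$ be given by Lemma \ref{l-res} with $k=c_3\Lambda$, where $c_3=c_3(n)\le1$ is chosen below. Multiplying \eqref{e-res} by $v-w$ and using $|Y|^2\le\la Y,\beta\nabla v\ra$, we get
\begin{equation}\label{e-energy}
\int\big(|Y|^2+2k\beta^2(v-w)^2\big)dm\le E.
\end{equation}
Thus $H:=\Div_mY-\la\nabla\varphi,Y\ra=k\beta(v-w)$ has $\int H^2dm\le c_3\Lambda E$. By \eqref{e-Bochner}, \eqref{e-Kato} and \eqref{e-floor}--\eqref{e-energy},
\begin{equation}\label{e-cap}
\int\big|\nabla|Y|\big|^2dm\le\int\big(2H^2+3|Y|^2|\nabla\varphi|^2\big)dm+4T^2\e_1\le CK^2\Lambda E.
\end{equation}
This step uses the curvature on all of $M$, and not just on $G$.

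Let $\eta=\min\{1,K^{-3/2}\log_+(T/|Y|)\}$. Then $\eta=1$ where $|Y|\le2T_1$, $\eta=0$ where $|Y|\ge T$, and $|Y||\nabla\eta|\le K^{-3/2}|\nabla|Y||$. The $1$-form $X=\vartheta_1\eta Y=\vartheta_1\eta\,e^{-\varphi}dv$ satisfies
$$dX+d\varphi\wedge X=d(\vartheta_1\eta)\wedge Y,\qquad\Div_mX-\la d\varphi,X\ra=\vartheta_1\eta H+\la\nabla(\vartheta_1\eta),Y\ra.$$
Apply Lemma \ref{l-Witten} over each of the disjoint caps. By \eqref{e-floor}--\eqref{e-cap},
$$\Lambda\int|X|^2dm\le C\big(c_3\Lambda E+K^{-1}\Lambda E+K^{-2}\Lambda E+T^2\e_1\big)\le C(c_3+K^{-1})\Lambda E.$$

Let $v'=\rho(|Y|/T_1)\,v$ and $w'=\max\{-\vartheta_0,\min\{v',\vartheta_0\}\}$. Where $\vartheta_0>0$, we have $\beta|\nabla v'|\le|X|+T_1^{-1}|\nabla|Y||$. Hence
$$E(w')\le2\int|X|^2dm+CK^{-2}E+E(\vartheta_0)\le C(c_3+K^{-1})E,$$
with $C$ independent of $c_3$. This is at most $E/2$ if $c_3$ is small and $K$ is large. Finally, $|w'-w|\le|v'-w|\le|v-w|+|Y|/T_1$. So the bound on $w'-w$ follows from \eqref{e-energy}.
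\end{proof}

\begin{proof}[Proof of Theorem \ref{t-sheet}]
Put $\Lambda_j=2^j$, $\delta_j=\e_1/\Lambda_j$ and $\varphi_{j,y}=\varphi_{\Lambda_j,y}$. Choose $r_0>0$ such that, for every $z\in G'$, the map $F$ sends the $\bar g$-ball $B(z,4r_0)$ isometrically onto a ball of the same radius, and $\zeta_0=1$ and $|\phi-\phi(z)|\le1$ on $B(z,4r_0)$. Next choose an integer $\ell$ large in terms of $r_0$ and $\e_1$. Finally, let $\cY$ be a maximal $r$-separated subset of $\Sn$, with $r\le\Lambda_\ell^{-1/2}$ small, and let $Z=G'\cap F^{-1}(\cY)$. The number $|\cY|$ is comparable to $r^{-n}$, and
\begin{equation}\label{e-net}
\frac{\Lambda_j^{n/2}}{|\cY|}\sum_{y\in\cY}e^{-\varphi_{j,y}}\le C\quad(j\le\ell),\qquad\frac1{|\cY|}\sum_{z\in Z}e^{-\phi(z)}\ge c.
\end{equation}
The second inequality holds because, for small $r$, the balls $B(z,r)$ with $z\in Z$ cover a compact subset of $G'$ of measure at least $\frac12$. For a family $w=(w_y)_{y\in\cY}$ of functions on $G$, define
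$$\|w\|_j^2=\frac{\Lambda_j^{n/2}}{|\cY|}\sum_{y\in\cY}\int_G|w_y|^2e^{-2\varphi_{j,y}}dm.$$

\emph{Step 1: transporting labels through the scales.} Fix signs $(\xi_z)_{z\in Z}\in\{\pm1\}^Z$, and let
$$w_y^\ell=\sum_{z\in Z,\ F(z)=y}\xi_z\,\rho\big(d_{\bar g}(z,\cdot)/r_0\big).$$
The summands have disjoint supports. We claim that there are families $w^j$, $0\le j\le\ell$, with $|w_y^j|\le\zeta_0$ and
\begin{equation}\label{e-ind}
\|\nabla w^j\|_j^2\le\Lambda_j\delta_j^{1/2},\qquad\|w^j-w^{j+1}\|_j^2\le C\delta_j^{1/16}\quad(j<\ell).
\end{equation}
The first inequality holds for $j=\ell$, because its left side is at most $Cr_0^{-2}e^{-c\Lambda_\ell r_0^2}$.

Suppose that $w^{j+1}$ has been constructed, and let $\Lambda,\delta,K$ refer to the index $j$. Put $\hat w_y=\rho(16\varphi_{j,y}/K^2)\,w_y^{j+1}$. Since $\varphi_{j+1,y}\le2\varphi_{j,y}+1$, we have $e^{-2\varphi_{j,y}}\le C\delta^{-1/4}e^{-2\varphi_{j+1,y}}$ on the support of $\hat w_y$. Where the cutoff differs from $1$, we have $e^{-\varphi_{j,y}}\le\delta^{1/16}$. Together with \eqref{e-net}, this gives
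$$\Lambda^{-1}\|\nabla\hat w\|_j^2+\|\hat w-w^{j+1}\|_j^2\le C\delta^{1/16}.$$
The caps $\{\varphi_{j,y}\le3K^2\}$ have radius at most $CK\Lambda^{-1/2}$. So a greedy colouring divides $\cY$ into at most $CK^n\Lambda^{-n/2}|\cY|$ sparse sets. For each such set $\cY'$, apply Lemma \ref{l-improve} to $\sum_{y\in\cY'}\hat w_y$, and let $w_y^j$ be the part of the result which lies over the cap centred at $y$. Summing over the sparse sets,
$$\|\nabla w^j\|_j^2\le CK^n\Lambda\delta^{3/4}\le\Lambda\delta^{1/2},\qquad\|w^j-\hat w\|_j^2\le C\delta^{1/16}.$$
This proves \eqref{e-ind}.

\emph{Step 2: choosing one label.} Let $\E$ be the average over all choices of signs. For $z\in Z$, put
$$\chi_z^j=\rho\big(|\phi-\phi(z)|\big)\,\E\big[\xi_z\,w^j_{F(z)}\big].$$
Then $\chi_z^\ell=\rho(d_{\bar g}(z,\cdot)/r_0)$. Let $\gamma_{j,z}$ be the probability density on $\Sn$ proportional to $e^{-2\varphi_{j,F(z)}}$. For $j<\ell$, define
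\begin{align*}
I_j(z)&=\int_G\Big(\Lambda_j^{-1}|d\chi_z^j|_{\bar g}^2+|\chi_z^j-\chi_z^{j+1}|^2\Big)\gamma_{j,z}\,dv_{\bar g},\\
I_*(z)&=\int_G|f-f_0|^2(\chi_z^0)^2\,dv_{\bar g}.
\end{align*}
On the support of $\chi_z^j$ we have $e^{-\phi(z)}dv_{\bar g}\le C\,dm$. The signs are orthonormal with respect to $\E$. For each $y$, apply Bessel's inequality pointwise to $w_y^j$, $\nabla w_y^j$ and $w_y^j-w_y^{j+1}$. With \eqref{e-net}, \eqref{e-ind} and Proposition \ref{p-imm}(iii), this yields
$$\frac1{|\cY|}\sum_{z\in Z}e^{-\phi(z)}I_j(z)\le C\delta_j^{1/16},\qquad\frac1{|\cY|}\sum_{z\in Z}e^{-\phi(z)}I_*(z)\le C\e_1.$$
By the second inequality in \eqref{e-net} and the Cauchy-Schwarz inequality, there is $z\in Z$ with
$$\sqrt{I_*(z)}+\sum_{j<\ell}\sqrt{I_j(z)}\le C\sum_{j\ge0}\delta_j^{1/32}\le\omega.$$
We fix this $z$, drop it from the notation, and set $\chi=\chi^0$.

\emph{Step 3: the multiplicity stays one.} Let $N_j=N[\Gamma\circ\chi^j]$, and let $\bar N_j$ be its mean with respect to $\gamma_j$. Since $\gamma_{j+1}\le C\gamma_j$, the inequalities \eqref{e-N} and the Poincar\'e inequality of Lemma \ref{l-Witten} give
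$$|\bar N_{j+1}-\bar N_j|\le C\|N_{j+1}-\bar N_j\|_{L^2(\gamma_j)}\le C\sqrt{I_j}.$$
We have $0\le N_\ell\le1$, and $N_\ell=1$ on $B(F(z),r_0)$. So $|\bar N_\ell-1|\le\e_1$ because $\ell$ is large, and hence $|\bar N_0-1|\le\omega$. Finally, $\gamma_0$ is constant and $\int|\nabla N_0|^2\le CI_0\le\omega$. This proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{t-main}}\label{s-proof}

We first prove the estimate for smooth metrics, and then pass to limits.

\begin{proof}[Proof of Theorem \ref{t-quant}]
Call the given map $f_0$, and let $g_0=\lambda^2g$, with $\lambda>1$ so close to $1$ that $\cR(g_0)\ge n(n-1)-2\e$. Theorem \ref{t-smooth} provides a smooth map $f$ for which \eqref{e-setting} holds with $\tau^2=2\e$. Let $F$ and $\chi$ be given by Proposition \ref{p-imm} and Theorem \ref{t-sheet}. In this proof $d$ denotes the distance of the given metric.

For $i=1,2$, let $\Gamma_i(t)=\min\{1,(4t-i)_+\}$, and put
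$$\nu=|N[\Gamma_1\circ\chi]-1|+|N[\Gamma_2\circ\chi]-1|,\qquad\Omega=\{\nu<\tfrac13\}\subset\Sn.$$
Over $p\in\Omega$ there is a point with $\chi>\frac12$, because $N[\Gamma_2\circ\chi]>0$. There is only one, because $N[\Gamma_1\circ\chi]<\sqrt2$. Call it $\sigma(p)$. Then $\sigma:\Omega\to G$ is locally an inverse of $F$. By Proposition \ref{p-imm}(i), it is locally $(1+\omega)$-Lipschitz with respect to $d$, and $|f(\sigma(p))-p|\le\omega$.

The function $\eta=\rho(10\nu)$ has compact support in $\Omega$. By Theorem \ref{t-sheet}, there is $\omega_1=C\tau^\alpha$ with
$$\int_{\Sn}|\nabla\eta|^2+\operatorname{vol}\{\eta<1\}+\int_\Omega|f-f_0|^2\circ\sigma\le\omega_1.$$
Let $\Omega'$ be the set of points $p$ at which $\eta(p)=1$, $|f-f_0|(\sigma(p))\le\omega_1^{1/4}$, and the Hardy-Littlewood maximal function of $|\nabla\eta|$ is at most $1$. Its complement has volume at most $C\omega_1^{1/2}$, so $\Omega'$ is $\omega$-dense in $\Sn$.

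Fix $p\in\Omega'$, and consider the Lipschitz function $\psi=\eta\min\{4,d(\sigma(p),\sigma(\cdot))\}$ on $\Sn$. It satisfies $|\nabla\psi|\le1+\omega+4|\nabla\eta|$. Let $\psi_r$ be its average over balls of radius $r=\omega_1^{1/(n+2)}$. Moving the balls by rotations, we see that
$$|\nabla\psi_r|\le1+\omega+Cr^{-n/2}\omega_1^{1/2}\le1+\omega.$$
At points of $\Omega'$, the Poincar\'e inequality on dyadic balls gives $|\psi-\psi_r|\le Cr$. Since $\psi(p)=0$, we conclude that
$$d(\sigma(p),\sigma(p'))\le d_h(p,p')+\omega\qquad\text{for all }p,p'\in\Omega'.$$

For $p\in\Sn$, define $s(p)=\sigma(p^*)$, where $p^*\in\Omega'$ is within distance $\omega$ of $p$. Then $d_h(f_0(s(p)),p)\le\omega$ and $d(s(p),s(p'))\le d_h(p,p')+\omega$. Since $f_0$ is distance decreasing above scale $\frac1{50}$, we also have $d(s(p),s(-p))\ge\pi-\omega$. Therefore
$$d(s(p),s(p'))\ge d(s(p),s(-p))-d(s(p'),s(-p))\ge d_h(p,p')-\omega.$$
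As $\omega\le C\e^\alpha$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-GH}]
We may assume $\theta>0$. By the uniform convergence, there are numbers $\lambda_i>1$ tending to $1$ such that, for large $i$ and all $x,x'\in M_i$,
$$d_h(f_i(x),f_i(x'))\le\lambda_i\max\{d_{g_i}(x,x'),\theta\}\le\max\{\lambda_id_{g_i}(x,x'),\tfrac1{50}\}.$$
So Theorem \ref{t-quant} applies to $(M_i,\lambda_i^2g_i)$ and $f_i$, with $\e=\e_i\to0$. Since $X$ is compact, the Arzel\`a-Ascoli argument shows that the resulting maps $s_i$ subconverge to a distance preserving map $s:\Sn\to X$ with $f\circ s=\mathrm{id}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Apply Corollary \ref{c-GH} with $M_i=M$, $f_i=f$ and $X=(M,d)$. We obtain a distance preserving map $s:\Sn\to M$ with $f\circ s=\mathrm{id}$. Its image is compact, and it is open by invariance of domain. Since $M$ is connected, $s$ is onto. Hence $f=s^{-1}$ is a distance isometry.
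\end{proof}

\end{document}
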